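\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{Rectifiability of sub-elliptic harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R03 (Primary), 31E05, 28A75, 35R35 (Secondary)}
\keywords{Harmonic measure, Kohn Laplacian, Heisenberg group, rectifiability, Rellich identity, free boundary problems}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\He}{\mathbb{H}^{n}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\Lap}{\Delta}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}

\numberwithin{equation}{section}
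\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
\emph{Sub-elliptic harmonic measure} is the harmonic measure of the Kohn Laplacian in a domain of the Heisenberg group $\He$, $n \geq 1$. We prove that if it is absolutely continuous with respect to the Hausdorff measure of codimension one on a set of finite measure, then it is rectifiable on that set. No regularity is required of the domain. The Euclidean counterpart is a theorem of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa, and Volberg. Our proof uses no singular integrals. Its main tool is a Rellich-type inequality, in which the commutator term is absorbed by a separate estimate for the vertical derivative.
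\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Harmonic measure and rectifiability}
Fix $n \geq 1$, and consider in $\R^{2n+1}$ the vector fields
\[ X_{i} := \partial_{x_{i}} - \tfrac{y_{i}}{2}\partial_{t}, \qquad Y_{i} := \partial_{y_{i}} + \tfrac{x_{i}}{2}\partial_{t}, \qquad T := \partial_{t}, \qquad 1 \leq i \leq n, \]
and the \emph{Kohn Laplacian} $\Lap := \sum_{i} (X_{i}^{2} + Y_{i}^{2})$. They are left invariant on the Heisenberg group $\He$, a metric space of Hausdorff dimension $Q := 2n + 2$. We write $\nabla$ for the horizontal gradient and $\calH$ for the $(Q-1)$-dimensional Hausdorff measure. The words \emph{harmonic} and \emph{subharmonic} always refer to $\Lap$.

A domain $\Omega \subset \He$ and a pole in $\Omega$ determine a harmonic measure $\omega$ on $\partial \Omega$. The Dirichlet problem with data in $L^{p}(\calH|_{\partial \Omega})$ can only be solved if $\omega \ll \calH|_{\partial \Omega}$. We ask what this absolute continuity says about the geometry of $\partial \Omega$.

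An \emph{intrinsic regular hypersurface} is, locally, a level set of a continuous function whose horizontal gradient is continuous and non-zero \cite{FSSC}. A set is \emph{rectifiable} if countably many such hypersurfaces cover it up to an $\calH$ null set. It is \emph{purely unrectifiable} if it meets each such hypersurface in an $\calH$ null set. A measure is \emph{rectifiable} if it is absolutely continuous with respect to $\calH$ and vanishes outside a rectifiable set.

\begin{thm}\label{main1}
Let $\Omega \subset \He$ be an arbitrary domain with harmonic measure $\omega$, and let $E \subset \partial \Omega$ be a Borel set with $\calH(E) < \infty$. If $\omega|_{E} \ll \calH|_{E}$, then $\omega|_{E}$ is rectifiable.
\end{thm}

Together with the Lebesgue decomposition, this gives:

\begin{cor}
Let $E \subset \partial \Omega$ be a Borel set of $\sigma$-finite $\calH$ measure. If $\calH|_{E} \ll \omega|_{E}$, then $E$ is rectifiable. If $E$ is purely unrectifiable, then $\omega|_{E} \perp \calH|_{E}$.
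\end{cor}

Theorem \ref{main1} follows from a local statement. We say that a subharmonic function $u$ is of \emph{Green type} if $u \geq 0$, and $u = 0$ almost everywhere with respect to the Riesz measure $\mu := \Lap u$. The upper density of $\mu$ is $\Theta^{\ast}(\mu,p) := \limsup_{r \to 0} r^{1-Q}\mu(B(p,r))$.

\begin{thm}\label{main2}
Let $u$ be of Green type in an open subset of $\He$, and let $\mu := \Lap u$. Then the set
\[ S := \{p : u(p) = 0 \text{ and } 0 < \Theta^{\ast}(\mu,p) < \infty\} \]
is rectifiable.
\end{thm}

\subsection{A Rellich inequality}
For Euclidean harmonic functions, $|\nabla u|^{2}$ is subharmonic. This fails in $\He$ because of a commutator term involving $Tu$. We use the following substitute, valid where $u$ is close to a horizontal linear function of slope one.

\begin{thm}\label{main3}
There are constants $\kappa_{1},C > 0$ and a horizontal vector field $\calR[u]$, whose components are fixed polynomials in $u$ and its horizontal derivatives of order at most three, with the following properties. Let $u$ be smooth and positive, and write
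\[ \mathfrak{e}[u] := \big||\nabla u|^{2} - 1\big| + u|\nabla^{2}u| + u^{2}|\nabla Tu|. \]
At every point where $\mathfrak{e}[u] \leq \kappa_{1}$, we have $|\calR[u]| \leq C\mathfrak{e}[u]$ and
\begin{equation}\label{rellich} \Div \calR[u] \geq \tfrac{1}{2}u|\nabla^{2}u|^{2} - C\left(|\Lap u| + u|\nabla \Lap u| + u^{2}|T\Lap u|\right). \end{equation}
Moreover, if $\Lambda > 1$, then $\calR[\Lambda x_{1}] = -c_{\Lambda}X_{1}$ for a constant $c_{\Lambda} > 0$.
\end{thm}

Informally, \eqref{rellich} says that the average slope of a nearly flat harmonic function cannot decrease towards its zero set.

The proof of Theorem \ref{main2} has three steps. In Section \ref{s:blowup}, we consider the largest number $\Lambda(p)$ such that some blow-up of $u$ at $p$ dominates a half-space solution of slope $\Lambda(p)$. We normalise $u$ so that $\Lambda$ is slightly larger than $1$ on a compact set $K$, and zoom in to a scale where this slope is seen.

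At that scale, we let $v \leq u$ solve a Bernoulli free boundary problem with slope $1$, for which the zero set of $u$ is an obstacle. The set $\{v > 0\}$ has finite perimeter. The maximality of $\Lambda$ keeps its boundary flat at all scales, also where it touches $K$ (Sections \ref{s:improvement}--\ref{s:flat}). So, apart from a small exceptional set, the contact set is rectifiable.

Finally, suppose that the contact set is negligible. Then the slope of $v$ drops from $\Lambda$ at the top scale to $1$ on the boundary, and Theorem \ref{main3} rules this out (Section \ref{s:contact}).

\subsection{Previous work}

\subsubsection{Elliptic and parabolic problems}
Dahlberg \cite{Da} proved that harmonic measure and surface measure are mutually absolutely continuous on Euclidean Lipschitz domains. The converse problem was solved for simply connected planar domains by Pommerenke \cite{Po}, and was raised for general domains by Bishop \cite{Bi}. The Euclidean version of Theorem \ref{main1} is due to Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa, and Volberg \cite{AHM}. Their proof rests on deep results about the Riesz transform \cite{ENV,NTV}.

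For Ahlfors regular boundaries, there is a second method, due to Lewis and Vogel \cite{LV} and Hofmann, Le, Martell, and Nystr\"om \cite{HLMN}. It starts from an integration by parts for $u|\nabla^{2}u|^{2}$, and Theorem \ref{main3} is a replacement for that step. For the heat equation above a parabolic Lipschitz graph, a quantitative converse was found by Bortz, Hofmann, Martell, and Nystr\"om \cite{BHMN}.

\subsubsection{Sub-elliptic problems}
In $\He$, the results known to us deduce properties of solutions, or of $\omega$, from the regularity of $\partial \Omega$; see Jerison \cite{Je}, Capogna, Garofalo, and Nhieu \cite{CGN}, and Orponen and Villa \cite{OV}. We are not aware of an earlier version of Theorem \ref{main1}, even for Ahlfors regular boundaries.

The route through singular integrals is not presently available. Chousionis and Mattila \cite{CM} proved that the Heisenberg Riesz transform is unbounded on certain self-similar sets, but we know of no analogue of \cite{NTV}. Moreover, Chousionis, Li, and Young \cite{CLY} showed that this operator can be unbounded on an intrinsic Lipschitz graph in $\mathbb{H}^{1}$. Merlo's rectifiability criterion \cite{Me} assumes that all tangent measures are flat and that the lower density is positive. Neither is known in advance in our situation.

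\subsubsection{The Rellich identity approach}
The idea behind Theorem \ref{main3} comes from \cite{OV}, where the Dirichlet and Neumann problems are solved in certain domains of $\mathbb{H}^{1}$ ruled by vertical lines. The Rellich identity for $\Lap$ contains the term $\int Yu \, Tu$, which has no sign. Orponen and Villa control it by estimating vertical derivatives separately, as one treats time derivatives in parabolic problems. They apply energy identities to $T^{\alpha}u$, write $T = XY - YX$, and integrate by parts. In this way they bound $T^{1/2}u$ on the boundary in terms of the normal derivative.

Fractional powers of $T$ need the vertical ruling, which we do not have. We follow the same scheme with whole powers of $T$, weighted by powers of $u$, and with $\nabla u$ and its rotation in place of $X$ and $Y$. The integral of $u(Tu)^{2}$ takes over the role of $\|T^{1/2}u\|_{L^{2}(\partial \Omega)}^{2}$.

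Our other debts are to free boundary theory. The auxiliary functional is a variant of that of Alt and Caffarelli \cite{AC}; see \cite{CS} for obstacles, and \cite{FFM} for Lipschitz regularity in step two groups. The perimeter bound follows Bucur \cite{Bu}, and Section \ref{s:improvement} adapts the method of De Silva \cite{DS}. Blow-ups of Green functions were used in this subject by Kenig and Toro \cite{KT}.

\subsection{Open problems}
Our results are qualitative, and Theorem \ref{main3} uses the Heisenberg commutation relations. We do not answer the following questions.

\begin{question}
If $\partial \Omega \subset \He$ is Ahlfors regular and $\omega \in A_{\infty}(\calH|_{\partial \Omega})$, does $\partial \Omega$ admit a corona decomposition by intrinsic Lipschitz graphs?
\end{question}

\begin{question}
Does Theorem \ref{main1} hold in every Carnot group?
\end{question}

\section{Preliminaries}

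\subsection{The Heisenberg group}
We write $\He = \R^{2n} \times \R$, with the group law
\[ (z,t) \cdot (z',t') = (z + z',t + t' + \tfrac{1}{2}\langle Jz,z' \rangle), \qquad J(a,b) := (-b,a) \text{ for } a,b \in \R^{n}, \]
the dilations $\delta_{r}(z,t) = (rz,r^{2}t)$, and the metric $d(p,q) = \|q^{-1} \cdot p\|$, where $\|(z,t)\| = (|z|^{4} + 16t^{2})^{1/4}$. Balls are open, and $B(r) := B(0,r)$. Lebesgue measure is denoted by $|\cdot|$, and Euclidean distance by $|p - q|_{E}$.

We list the fields $X_{i},Y_{i}$ as $Z_{1},\ldots,Z_{2n}$, so that $[Z_{i},Z_{l}] = \langle Je_{i},e_{l} \rangle T$. An $\R^{2n}$-valued function $A$ is identified with the vector field $\sum A_{i}Z_{i}$, and $\Div A = \sum Z_{i}A_{i}$. The array of all horizontal derivatives of order $m$ is $\nabla^{m}u$, and $W^{1,2}$ is the horizontal Sobolev space. We rescale functions by
\[ u_{p,r}(q) := r^{-1}u(p \cdot \delta_{r}(q)). \]

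For $e \in \R^{2n}$, let $\ell_{e}(z,t) := \langle e,z \rangle$. The unitary group acts on $\He$ by isometric automorphisms which preserve $\Lap$, so any unit vector can be rotated to $e_{1}$. We abbreviate $x := x_{1}$, $X := X_{1}$, $Y := Y_{1}$, and $\W := \{x = 0\} \cong \R^{2n}$. Every point is uniquely of the form $\xi \cdot \exp(xX)$ with $\xi \in \W$. In the coordinates $(x,\xi)$ we have $X = \partial_{x}$, and $|\xi|$ is the Euclidean norm of $\xi$.

\subsection{Densities and sets of finite perimeter}
Let $\mu$ be a Radon measure and $A$ a Borel set. If $\Theta^{\ast}(\mu,\cdot) \geq \lambda$ on $A$, then $\mu(A) \gtrsim \lambda \calH(A)$. If $\Theta^{\ast}(\mu,\cdot) \leq \lambda$ on $A$, then $\mu(A) \lesssim \lambda \calH(A)$. Also,
\begin{equation}\label{density} \mu(B(p,r) \setminus A) = o(r^{Q-1}) \qquad \text{for $\calH$ a.e. } p \in A. \end{equation}
See \cite[2.10.19]{Fe}. In particular, $\Theta^{\ast}(\mu,\cdot) < \infty$ holds $\calH$ a.e., and $\mu|_{S}$ and $\calH|_{S}$ have the same null sets in Theorem \ref{main2}. We will use the structure theorem of Franchi, Serapioni, and Serra Cassano:

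\begin{thm}[{\cite[Section 7]{FSSC}}]\label{t:FSSC}
Let $E$ have locally finite horizontal perimeter in an open set $D \subset \He$. The points of $D$ at which both $E$ and its complement have positive upper Lebesgue density form a rectifiable set.
\end{thm}

\subsection{Subharmonic functions}
The fundamental solution of $-\Lap$ is $G = c\|\cdot\|^{2-Q}$, and we write $G \ast \mu(p) = \int G(q^{-1} \cdot p) \, d\mu(q)$. Subharmonic functions are upper semicontinuous, so non-negative ones are locally bounded. Besides the maximum principle, Harnack's inequality, and interior estimates, we need the following standard facts \cite{BLU,TW}. Here $u,u_{k} \geq 0$ are subharmonic and $\mu = \Lap u$.

\begin{itemize}
\item[(P1)] The function $u + G \ast (\mu|_{B})$ is harmonic in $B$, for any ball $B$ compactly contained in the domain of $u$.
\item[(P2)] A locally bounded sequence $(u_{k})$ has a subsequence which converges in $L^{1}_{\loc}$ and weakly in $W^{1,2}_{\loc}$ to a subharmonic function $u$, and then $\Lap u_{k} \rightharpoonup \Lap u$. If $u$ is continuous, then $(u_{k} - u)^{+} \to 0$ locally uniformly.
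\item[(P3)] The function $u$ is quasicontinuous and lies in $W^{1,2}_{\loc}$. The measure $\mu$ vanishes on sets of zero capacity, and $\int \langle \nabla u,\nabla \phi \rangle = -\int \phi \, d\mu$ for compactly supported quasicontinuous $\phi \in W^{1,2}$.
\item[(P4)] If $\nu$ is a finite measure, then $|\{G \ast \nu \geq \lambda\}| \lesssim (\|\nu\|/\lambda)^{Q/(Q-2)}$. If also $\nu(B(q,r)) \lesssim r^{Q-1}$ for all balls, then $G \ast \nu$ is H\"older continuous.
\end{itemize}

\begin{lemma}\label{l:growth}
Let $u \geq 0$ be subharmonic near $\bar{B}(p,2r)$. If $u(p) = 0$ and $\mu(B(p,s)) \leq As^{Q-1}$ for $s \leq 2r$, then $u \lesssim Ar$ in $B(p,r)$.
\end{lemma}

\begin{proof}
The harmonic function $u + G \ast (\mu|_{B(p,2r)})$ dominates $u$, and its value at $p$ is $\lesssim Ar$. Apply Harnack's inequality.
\end{proof}

If $f$ is smooth and $\nabla f \neq 0$ on a compact set, then $\Lap e^{\gamma f} > 0$ on that set for large $\gamma$. This gives Hopf's lemma in the following form, as in \cite{Bo}.

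\begin{lemma}\label{l:hopf}
Let $f$ be smooth, with $f(q) = 0$ and $\nabla f(q) \neq 0$. Let $h$ be positive and harmonic in $\{f > 0\}$ near $q$. Then there is a smooth function $\phi$ with $\phi(q) = 0$ and $\nabla \phi(q) = c\nabla f(q)$, $c > 0$, such that near $q$ we have $\phi \leq h$ on $\{f > 0\}$ and $\phi \leq 0$ on $\{f \leq 0\}$.
\end{lemma}

\begin{proof}
Let $\tilde{f} := f - |\cdot - q|_{E}^{2}$ and $\phi := c'(e^{\gamma \tilde{f}} - 1)$, with $\gamma$ large and $c'$ small. Apply the maximum principle in the intersection of $\{\tilde{f} > 0\}$ with a small ball centred at $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} assuming Theorem \ref{main2}]
Harmonic measure of an unbounded domain is the increasing limit of the harmonic measures of $\Omega \cap B(R)$, restricted to $\partial \Omega$. So we may assume that $\Omega$ is bounded. If $o$ is the pole, then $u := G(o^{-1} \cdot) - G \ast \omega$ is non-negative and subharmonic in $\He \setminus \{o\}$, with Riesz measure $\omega$. It is the Green function of $\Omega$, so it vanishes on $\partial \Omega$ outside a set of zero capacity. Hence $u$ is of Green type.

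We have $\Theta^{\ast}(\omega,\cdot) < \infty$ at $\omega$ a.e. point of $E$, since $\omega|_{E} \ll \calH$. We have $\Theta^{\ast}(\omega,\cdot) > 0$ at $\omega$ a.e. point of $E$, since $\calH(E) < \infty$. Thus $\omega(E \setminus S) = 0$.
\end{proof}

\section{The Rellich inequality}\label{s:rellich}

\begin{proof}[Proof of Theorem \ref{main3}]
Write
\[ f := \Lap u, \qquad \theta := Tu, \qquad g := \tfrac{1}{2}(|\nabla u|^{2} - 1), \qquad N := \nabla u, \qquad W := J\nabla u. \]
We let $N$ and $W$ act as derivations. The commutation relations give
\[ Nu = 1 + 2g, \quad Wu = 0, \quad \Div N = f, \quad \Div W = -n\theta, \quad Tg = N\theta, \quad \Lap \theta = Tf, \]
and the Bochner formula
\begin{equation}\label{bochner} \Lap g = |\nabla^{2}u|^{2} - 2W\theta + Nf. \end{equation}
Note that $|\theta| + |\nabla g| \lesssim |\nabla^{2}u|$. The symbol $\simeq$ will denote equality up to
\[ O(\kappa_{1})\left(u|\nabla^{2}u|^{2} + u^{3}|\nabla \theta|^{2}\right) + O\left(|f| + u|\nabla f| + u^{2}|Tf|\right). \]

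Set $\calR_{1} := u\nabla g - gN + 2u\theta W$. By \eqref{bochner},
\begin{equation}\label{form1} \Div \calR_{1} = u|\nabla^{2}u|^{2} - 2nu\theta^{2} + uNf - gf. \end{equation}
The negative term $-2nu\theta^{2}$ comes from the commutator. To absorb it, we need a second vector field whose divergence controls $u\theta^{2}$. Set
\begin{align*}
\calR_{2} & := ug\nabla g - \tfrac{1}{2}g^{2}N + 2ug\theta W, & \calR_{3} & := u^{2}\theta\big((Wg)N - (Ng)W\big),\\
\calR_{4} & := \tfrac{1}{2}u^{2}\theta^{2}N, & \calR_{5} & := u^{3}\theta \nabla \theta.
\end{align*}
Using \eqref{bochner} again,
\begin{align*}
\Div \calR_{2} & = u|\nabla g|^{2} + 2u\theta Wg + ug(|\nabla^{2}u|^{2} - 2n\theta^{2}) + ugNf - \tfrac{1}{2}g^{2}f\\
& \simeq u|\nabla g|^{2} + 2u\theta Wg.
\end{align*}
The cross term $2u\theta Wg$ has no sign, and $\calR_{3}$ is chosen to remove it. We have
\[ \Div \calR_{3} = 2u(1 + 2g)\theta Wg + u^{2}(N\theta \, Wg - W\theta \, Ng) + u^{2}\theta\big([N,W]g + fWg + n\theta Ng\big). \]
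The commutator $[N,W]$ equals $(1 + 2g)T$ plus a horizontal vector field of length $\lesssim |\nabla^{2}u|$. Since $Tg = N\theta$, it follows that
\[ \Div \calR_{3} \simeq 2u\theta Wg + u^{2}(N\theta \, Wg - W\theta \, Ng) + u^{2}\theta N\theta. \]
The last two fields give the energy identities for $\theta$:
\[ \Div \calR_{4} \simeq u\theta^{2} + u^{2}\theta N\theta \qquad \text{and} \qquad \Div \calR_{5} \simeq u^{3}|\nabla \theta|^{2} + 3u^{2}\theta N\theta. \]
Let $\calR' := \calR_{2} - \calR_{3} + \tfrac{1}{10}\calR_{4} + \tfrac{3}{10}\calR_{5}$. The terms $u\theta Wg$ and $u^{2}\theta N\theta$ cancel, and
\[ \Div \calR' \simeq u|\nabla g|^{2} - u^{2}(N\theta \, Wg - W\theta \, Ng) + \tfrac{3}{10}u^{3}|\nabla \theta|^{2} + \tfrac{1}{10}u\theta^{2}. \]
The vectors $N$ and $W$ are orthogonal and have the same length, so
\[ u^{2}|N\theta \, Wg - W\theta \, Ng| \leq (1 + 2g)u^{2}|\nabla \theta||\nabla g| \leq (1 + 2g)\left(u|\nabla g|^{2} + \tfrac{1}{4}u^{3}|\nabla \theta|^{2}\right). \]
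Up to the permitted errors, we therefore have $\Div \calR' \geq \tfrac{1}{20}u^{3}|\nabla \theta|^{2} + \tfrac{1}{10}u\theta^{2}$.

Define $\calR[u] := \calR_{1} + 20n\calR'$. By \eqref{form1}, $\Div \calR[u] \geq u|\nabla^{2}u|^{2} + nu^{3}|\nabla \theta|^{2}$ up to the same errors. This proves \eqref{rellich} for small $\kappa_{1}$. The bound $|\calR[u]| \lesssim \mathfrak{e}[u]$ is clear from the formulae. Finally, if $u = \Lambda x$, then $g$ is a positive constant, $\theta = 0$, and $\calR[u] = -(g + 10ng^{2})\Lambda X$.
\end{proof}

\section{Blow-ups and the maximal slope}\label{s:blowup}

Let $u,\mu,S$ be as in Theorem \ref{main2}. A \emph{blow-up} of $u$ at $p \in S$ is an $L^{1}_{\loc}(\He)$ limit of functions $u_{p,r_{k}}$ with $r_{k} \to 0$. By Lemma \ref{l:growth} and (P2), the blow-ups at $p$ form a non-empty compact family of subharmonic functions satisfying $0 \leq U \lesssim_{p} \|\cdot\|$. One of them is non-zero, since $\Theta^{\ast}(\mu,p) > 0$. A blow-up at $0$ of a blow-up at $p$ is again a blow-up at $p$.

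\begin{definition}
The \emph{maximal slope} $\Lambda(p)$ is the largest $\lambda \geq 0$ such that $U \geq \lambda \ell_{e}^{+}$ for some blow-up $U$ at $p$ and some unit vector $e$.
\end{definition}

For $\lambda > 0$ and $j \in \N$, let $A_{j}(\lambda)$ consist of the points $p \in S$ such that $B(p,2/j)$ lies in the domain of $u$, $\mu(B(p,r)) \leq jr^{Q-1}$ for $r \leq 1/j$, and
\begin{equation}\label{form2} \int_{B(j)} (\lambda \ell_{e}^{+} - u_{p,r})^{+} \geq 1/j \qquad \text{for all } |e| = 1 \text{ and } 0 < r \leq j^{-2}. \end{equation}
These are Borel sets. By compactness, $\{p \in S : \Lambda(p) < \lambda\} = \bigcup_{j} A_{j}(\lambda)$.

\begin{lemma}\label{l:slope}
Let $p_{k} \in \He$ and $r_{k} \to 0$. Suppose that $0 \leq w_{k} \leq u_{p_{k},r_{k}}$ in an open set $D$, and $w_{k} \to w$ in $L^{1}_{\loc}(D)$. Let $q \in D$ be a limit of points $q_{k}$ with $p_{k} \cdot \delta_{r_{k}}(q_{k}) \in A_{j}(\lambda)$. Then $w \lesssim j\,d(\cdot,q)$. Moreover, if $\phi$ is smooth, $\phi(q) = 0$, and $\phi \leq w$ near $q$, then $|\nabla \phi(q)| \leq \lambda$.
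\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{l:growth}. Suppose that $\nabla \phi(q) = \lambda' e$ with $\lambda' > \lambda$ and $|e| = 1$. Since $\phi_{q,s} \to \lambda' \ell_{e}$ as $s \to 0$, we may fix $s > 0$ such that $\int_{B(j)} (\lambda \ell_{e}^{+} - w_{q,s})^{+} < 1/j$. The same inequality holds for $(w_{k})_{q_{k},s}$ when $k$ is large. This violates \eqref{form2} at the point $p_{k} \cdot \delta_{r_{k}}(q_{k})$ and the scale $sr_{k}$.
\end{proof}

\begin{proposition}\label{p:blowup}
For $\mu$ a.e. $p \in S$, we have $\Lambda(p) > 0$. Moreover, there is a unit vector $e$ and a continuous blow-up $U$ at $p$, harmonic in $\{U > 0\}$, such that $U = \Lambda(p)\ell_{e}$ on $\{\ell_{e} \geq 0\}$.
\end{proposition}

\begin{proof}
For $\mu$ a.e. $p \in S$, the relation \eqref{density} holds for all the sets $A_{j}(\lambda)$ which contain $p$, with $\lambda$ rational. Fix such a point, a blow-up $U$ at $p$, and a rational $\lambda > \Lambda(p)$. Then $p \in A_{j}(\lambda)$ for some $j$. By \eqref{density}, Lemma \ref{l:slope} applies to $w = U$ at every $q \in \spt \Lap U$. Consequently, $U$ is continuous, and harmonic in $\{U > 0\}$. Also,
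\begin{equation}\label{form3} \phi \leq U \text{ near } q \quad \text{and} \quad \phi(q) = U(q) = 0 \qquad \Longrightarrow \qquad |\nabla \phi(q)| \leq \Lambda(p) \end{equation}
for smooth $\phi$. (If $q \notin \spt \Lap U$, then $U \equiv 0$ near $q$, and $\nabla \phi(q) = 0$.)

Now take $U \not\equiv 0$. Any two points are joined by finitely many horizontal segments, so some segment runs from $\{U > 0\}$ to $\{U = 0\}$. After a translation and a rotation, $U(0) > 0 = U(\exp(sX))$ for some $s > 0$. Choose $M$ so large that $U > 0$ on $\{x = 0, \, M|\xi|^{2} \leq s\}$. The function $x + M|\xi|^{2}$ attains its minimum $c \leq s$ over $\{U = 0, \, x \geq 0\}$ at a point $q$, and necessarily $x(q) > 0$. Lemma \ref{l:hopf}, with $f = c - x - M|\xi|^{2}$, gives a function $\phi$ as in \eqref{form3} with $\nabla \phi(q) \neq 0$. Hence $\Lambda(p) > 0$.

Finally, take a blow-up with $U \geq \Lambda(p)\ell_{e}^{+}$. The function $U - \Lambda(p)\ell_{e}$ is non-negative and harmonic in $\{\ell_{e} > 0\}$. If it were positive, Lemma \ref{l:hopf} would show that the blow-ups of $U$ at $0$ dominate $(\Lambda(p) + c)\ell_{e}^{+}$ for some $c > 0$. This contradicts maximality, so the function vanishes identically.
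\end{proof}

\section{Improvement of flatness}\label{s:improvement}

In this section, the constants depend only on $n$.

\begin{definition}
Let $\epsilon \geq 0$, and let $D$ be open. The class $\calV_{\epsilon}(D)$ consists of the continuous functions $v \geq 0$ which are harmonic in $\{v > 0\}$ and satisfy the following conditions, whenever $\phi$ is smooth, $\phi(q) = v(q) = 0$, and $\nabla \phi(q) \neq 0$.
\begin{itemize}
\item[(V1)] If $\phi \leq v$ near $q$, then $|\nabla \phi(q)| \leq 1 + 2\epsilon$.
\item[(V2)] If $q \in \partial \{v > 0\}$ and $v \leq \phi^{+}$ near $q$, then $|\nabla \phi(q)| \geq 1$.
\end{itemize}
We say that $v$ is \emph{$\kappa$-flat} in $B(r)$ if $(\ell_{e} - \kappa r)^{+} \leq v \leq (\ell_{e} + \kappa r)^{+}$ in $B(r)$ for some unit vector $e$.
\end{definition}

\begin{proposition}\label{p:improvement}
There are $\rho_{0},\kappa_{0},c_{0} \in (0,\tfrac{1}{10})$ with the following property. Let $0 < \kappa \leq \kappa_{0}$ and $0 \leq \epsilon \leq c_{0}\kappa$. If $v \in \calV_{\epsilon}(B(1))$ is $\kappa$-flat in $B(1)$ and $0 \in \partial \{v > 0\}$, then $v$ is $\tfrac{\kappa}{8}$-flat in $B(\rho_{0})$.
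\end{proposition}

As in \cite{DS}, we need an oscillation estimate, and regularity for the linearised problem.

\begin{lemma}\label{l:oscillation}
There are $\vartheta,c_{1} \in (0,\tfrac{1}{2})$ with the following property. Let $v \in \calV_{\epsilon}(B(1))$ and $0 \in \overline{\{v > 0\}}$. Suppose that $(x + a)^{+} \leq v \leq (x + b)^{+}$ in $B(1)$, where $\epsilon/c_{1} < b - a \leq c_{1}$. Then the same bounds hold in $B(\vartheta)$ with $[a,b]$ replaced by a subinterval of length $(1 - \vartheta)(b - a)$.
\end{lemma}

\begin{proof}
Fix $s > 0$ such that the box $D := \{|x| \leq s, \, |\xi| \leq 2s\}$ lies in $B(1/4)$. Let
\[ \psi := c\left(e^{\gamma(x + s/4 - |\xi|^{2}/s)} - 1\right), \]
with $\gamma$ large and then $c$ small. On $D$ we have $\Lap \psi > 0$, $X\psi \gtrsim 1$, and $\psi \leq 1$. On $\partial D$ we have $\psi < 0$, except on the lid $\{x = s\}$. Fix $a_{0} \in (0,\tfrac{1}{4})$ such that $B(2a_{0}) \subset D$ and $\psi \gtrsim 1$ on $B(2a_{0})$.

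If $a \geq a_{0}$, the lemma follows from Harnack's inequality in $B(a_{0})$. Otherwise $|a| \leq a_{0}$, because $b \geq 0$ and we may take $c_{1} \leq a_{0}$. After a left translation by $\exp(-aX)$, we may assume that $x^{+} \leq v \leq (x + \kappa)^{+}$ in $B(1/2)$, where $\kappa := b - a$. It suffices to improve one of these bounds in $B(2a_{0})$.

The functions $v - x$ and $x + \kappa - v$ are non-negative and harmonic in $\{x > 0\} \cap B(1/2)$, and their sum is $\kappa$. By Harnack's inequality, one of them is at least $c'\kappa$ on the lid.

Suppose that this is $v - x$. Let $\phi := x + c'\kappa \psi$, so that $\phi \leq v$ on $\partial D$. Assume that $m := \max_{D}(\phi - v) > 0$. The maximum is attained at an interior point $q$, and $v(q) = 0$ because $\Lap \phi > 0$. Then (V1), applied to $\phi - m$, gives $1 + c'\kappa X\psi(q) \leq 1 + 2\epsilon$. This is false if $c_{1}$ is small. Hence $v \geq x + c'\kappa \psi$ in $D$.

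In the other case, let $\phi := x + \kappa - c'\kappa \psi$, and maximise $v - \phi$ over $D \cap \overline{\{v > 0\}}$. We have $\Lap \phi < 0$, and $|\nabla \phi| < 1$ for small $\kappa$. By (V2), the maximum cannot be positive. Hence $v \leq \phi^{+}$ in $D$.
\end{proof}

\begin{lemma}\label{l:neumann}
Let $w$ be continuous on $B(1/2) \cap \{x \geq 0\}$ and harmonic in the interior, with $|w| \leq 1$ and $w(0) = 0$. Suppose that no smooth function $\phi$ with $\Lap \phi > 0$ and $X\phi > 0$ locally touches $w$ or $-w$ from below at a point of $\W$. Then there is $a \perp e_{1}$ with $|a| \leq C$ such that $|w(q) - \ell_{a}(q)| \leq C\|q\|^{2}$.
\end{lemma}

\begin{proof}
Let $f := s - |\xi|^{2}/s - x$, where $s$ is so small that $D := \{x > 0, \, f > 0\}$ is compactly contained in $B(1/2)$. For large $\gamma$, the function $b := 1 - e^{-\gamma f}$ satisfies $0 \leq b \leq 1$, $\Lap b < 0$, and $Xb < 0$ on $\bar{D}$.

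Given $\delta \in (0,1)$, choose a smooth $\Phi$ with $|\Phi - w| \leq \delta$ on $\bar{D}$. Let $h$ minimise $\int_{D} |\nabla h|^{2}$ subject to $h = \Phi$ on $\{f = 0\}$. Then $h$ is a weak solution of $\Lap h = 0$ in $D$ and $Xh = 0$ on $\W$. The weak comparison principle gives $|h - \Phi| \leq C_{\Phi}b$.

We claim that $h$ is smooth up to the flat part of $\partial D$, with local bounds depending only on $\|h\|_{L^{2}(D)}$. The path corresponding to
\[ \exp(\pm r^{2}T) = \exp(rX)\exp(\pm rY)\exp(-rX)\exp(\mp rY) \]
does not leave $\{x > 0\}$ if it starts there. So a vertical difference of $h$ with step $\tau$ is locally bounded in $L^{2}$ by $|\tau|^{1/2}\|\nabla h\|_{2}$. Such differences are again weak solutions. By Caccioppoli's inequality and iteration, the vertical differences of order $m$ are $O(|\tau|^{m/2})$ in $L^{2}$, locally, for every $m$. It follows that all the derivatives $T^{m}h$ are weak solutions, and locally belong to the Euclidean space $H^{1}$. They solve the elliptic conormal problems
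\[ (\Lap + T^{2})T^{m}h = T^{m+2}h, \qquad XT^{m}h|_{\W} = 0. \]
Elliptic regularity and induction prove the claim.

By our hypothesis, $w - (h - \delta - \delta b)$ has no local minimum in $D$ or on the flat part of $\partial D$. It is non-negative on $\{f = 0\}$, hence on $\bar{D}$. The same argument applies to $-w$, so $|w - h| \leq 2\delta$. Letting $\delta \to 0$, we see that $w$ is smooth near $0$, with uniform bounds, and $Xw(0) = 0$. Taylor's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:improvement}]
Fix $\rho_{0} < \tfrac{1}{10}$ with $9C\rho_{0} \leq \tfrac{1}{10}$, where $C$ is the constant in Lemma \ref{l:neumann}. If the proposition fails, there are counterexamples $v_{i}$ with $\kappa_{i} \to 0$, $\epsilon_{i}/\kappa_{i} \to 0$, and $(x - \kappa_{i})^{+} \leq v_{i} \leq (x + \kappa_{i})^{+}$. Define
\[ w_{i} := (v_{i} - x)/\kappa_{i} \qquad \text{on } P_{i} := \overline{\{v_{i} > 0\}}. \]
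Then $|w_{i}| \leq 1$ and $w_{i}(0) = 0$. At any point of $P_{i} \cap \bar{B}(1/2)$, Lemma \ref{l:oscillation} can be iterated $m_{i}$ times, where $m_{i} \to \infty$. So the functions $w_{i}$ are uniformly H\"older continuous above scales which tend to zero. Along a subsequence, they converge to a continuous function $w$ on $B(1/2) \cap \{x \geq 0\}$, in the sense that $w_{i}(q_{i}) \to w(q)$ whenever $P_{i} \ni q_{i} \to q$. The limit is harmonic in the interior.

Starting outside $P_{i}$ and moving in the direction $X$, one meets $\partial \{v_{i} > 0\}$ before $x$ exceeds $\kappa_{i}$. Therefore, if $X\Phi > 0$, a local inequality $\Phi \leq v_{i}$ on $P_{i}$ extends to the complement of $P_{i}$.

Suppose that $\phi$ touches $w$ from below at $q \in \W$, with $\Lap \phi > 0$ and $X\phi > 0$. We may assume that the touching is strict. Then $x + \kappa_{i}(\phi + c_{i})$ touches $v_{i}$ from below at points $q_{i} \to q$, for suitable constants $c_{i} \to 0$. Since $\Lap \phi > 0$, we have $v_{i}(q_{i}) = 0$. Now (V1) gives $\kappa_{i}X\phi(q_{i}) \leq 2\epsilon_{i}$, which is false for large $i$. In the same way, (V2) shows that $\phi$ cannot touch $-w$ from below.

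Let $a$ be given by Lemma \ref{l:neumann}, and let $e$ be the unit vector in the direction of $e_{1} + \kappa_{i}a$. Since $|e_{1} + \kappa_{i}a| = 1 + O(\kappa_{i}^{2})$, we have $|v_{i} - \ell_{e}| \leq \kappa_{i}\rho_{0}/8$ on $P_{i} \cap B(3\rho_{0})$ for large $i$. By the extension property above, $v_{i}$ is $\tfrac{\kappa_{i}}{8}$-flat in $B(\rho_{0})$. This is a contradiction.
\end{proof}

\section{An auxiliary free boundary problem}\label{s:auxiliary}

We now start the proof of Theorem \ref{main2}. Let $\kappa > 0$ be a sufficiently small constant depending only on $n$, and set
\[ \epsilon := c_{0}\kappa \qquad \text{and} \qquad \kappa' := 8\kappa/\rho_{0}. \]
We require that $\kappa' \leq \kappa_{0}$. Further smallness will be needed in Corollary \ref{c:rectifiable} and Section \ref{s:contact}.

\subsection{The counter assumption}
Suppose that $S$ is not rectifiable. Since $\mu|_{S}$ and $\calH|_{S}$ have the same null sets, $S$ contains a purely unrectifiable Borel set of positive $\mu$ measure. By Proposition \ref{p:blowup}, after multiplying $u$ by a constant, we find $j \in \N$ and a compact, purely unrectifiable set
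\[ K \subset A_{j}(1 + 2\epsilon) \cap \{\Lambda \geq 1 + \epsilon\}, \qquad \mu(K) > 0. \]
From now on, implicit constants may depend on $j$. The choice of $\kappa$ does not.

Choose $p_{0} \in K$ at which both Proposition \ref{p:blowup} and \eqref{density}, with $A = K$, hold. Write $\Lambda := \Lambda(p_{0}) \in [1 + \epsilon,1 + 2\epsilon)$. After a rotation, there are scales $R_{k} \to 0$ such that
\[ u_{k} := u_{p_{0},R_{k}} \to U, \qquad U = \Lambda x \text{ on } \{x \geq 0\}. \]
The convergence is strong in $W^{1,2}_{\loc}$. Indeed, any function of Green type satisfies $2\int \psi|\nabla u|^{2} = \int u^{2}\Lap \psi$ for test functions $\psi$, and this applies to both $u_{k}$ and $U$.

Let $\mu_{k} := \Lap u_{k}$ and $K_{k} := \delta_{1/R_{k}}(p_{0}^{-1} \cdot K)$. By \eqref{density},
\[ \eta_{k} := \left(\mu_{k}(B(200) \setminus K_{k}) + 1/k\right)^{1/2} \to 0. \]
By the definition of $A_{j}$, for large $k$ we have
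\begin{equation}\label{form4} \mu_{k}(B(q,r) \cap K_{k}) \lesssim r^{Q-1}, \qquad q \in \He, \ r \leq 200. \end{equation}

\subsection{The minimiser}
Let $B := B(100)$ and $v_{k}^{0} := \min\{u_{k},\Lambda x^{+}\}$. By the direct method, the functional
\[ \calJ_{k}(w) := \int_{B} |\nabla (w - u_{k})|^{2} + |\{w > 0\} \cap B| \]
has a minimiser $v_{k}$ among the functions $w \geq 0$ with $w - v_{k}^{0} \in W_{0}^{1,2}(B)$. We drop the index $k$ in the next two statements.

\begin{lemma}\label{l:minimiser}
The minimiser has the following properties.
\begin{enumerate}
\item It satisfies $v \leq u$ and is of Green type in $B$. We write $\nu := \Lap v$.
\item The set $\{v > 0\}$ has locally finite perimeter in $B$.
\item Let $D \subset B$ be open, and let $\Phi$ be smooth in $D$. Suppose that $\Lap \Phi \leq 0$ on $\{\Phi > 0\}$, and $|\nabla \Phi|^{2} + 2v\Lap \Phi < 1$ on $\{\Phi \leq 0\}$. If $v \leq \Phi^{+}$ outside a compact subset of $D$, then $v \leq \Phi^{+}$ in $D$.
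\item Let $\Phi$ be smooth, with $\Phi^{+}$ compactly supported in $B$, and let $\zeta := (\Phi - v)^{+}$. Then
\begin{equation}\label{outward} \int |\nabla \zeta|^{2} + 2\int \zeta \Lap \Phi \leq |\{v = 0 < \Phi\}| + 2\int \Phi^{+} \, d\mu, \end{equation}
and consequently
\begin{equation}\label{outward2} \int \Phi^{+} \, d\nu \leq 2\int \Phi^{+} \, d\mu + \left(1 + \|\Phi^{+}\Lap \Phi\|_{\infty}\right)|\{v < \Phi\}|. \end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Comparison with $\min\{v,u\}$ shows that $\nabla (v - u)^{+} = 0$, so $v \leq u$. In particular, $v = 0$ holds $\mu$ a.e. We expand the square in $\calJ$ and use (P3). If $w \geq 0$ and $w - v \in W^{1,2}$ has compact support in $B$, we obtain
\begin{equation}\label{minimality} \int_{B} |\nabla v|^{2} + |\{v > 0\}| \leq \int_{B} |\nabla w|^{2} + |\{w > 0\}| + 2\int w \, d\mu. \end{equation}
The last term vanishes if $w \lesssim v$. Let $0 \leq \psi \leq 1$ be a test function. The competitors $(v - s\psi)^{+}$, with $s \searrow 0$, show that $v$ is subharmonic. The competitors $(1 \pm s\psi)v$ show that $\int \psi v \, d\nu = 0$. This proves (1).

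The competitor $(v - s\psi)^{+}$ also gives
\[ \int_{\{0 < v \leq s\psi\}} (|\nabla v|^{2} + 1) \leq \int_{\{v > s\psi\}} \left(s^{2}|\nabla \psi|^{2} - 2s\langle \nabla v,\nabla \psi \rangle\right) \leq C_{v,\psi}s, \qquad 0 < s < 1. \]
So the gradients of $\min\{v/s,1\}$ are bounded in $L^{1}(\{\psi = 1\})$. Letting $s \to 0$ proves (2).

For (3), put $\zeta := (v - \Phi^{+})^{+}$ in $D$, extended by zero, and take $w = v - \zeta$. Let $D' := \{\Phi \leq 0 < v\}$, and note that $\zeta = v$ on $D'$. By \eqref{minimality} and an integration by parts,
\begin{align*}
0 & \geq \int |\nabla \zeta|^{2} + 2\int \langle \nabla \Phi^{+},\nabla \zeta \rangle + |D'|\\
& = \int_{\{\Phi > 0\}} \left(|\nabla \zeta|^{2} - 2\zeta \Lap \Phi\right) + \int_{D'} \left(|\nabla \zeta - \nabla \Phi|^{2} + 1 - |\nabla \Phi|^{2} - 2v\Lap \Phi\right).
\end{align*}
It follows that $|D'| = 0$ and $\nabla \zeta = 0$. Hence $\zeta = 0$.

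For (4), take $w = v + \zeta$. Then
\[ \int \left(|\nabla w|^{2} - |\nabla v|^{2}\right) = 2\int \langle \nabla \Phi,\nabla \zeta \rangle - \int |\nabla \zeta|^{2} = -2\int \zeta \Lap \Phi - \int |\nabla \zeta|^{2}, \]
which gives \eqref{outward}. Since $v = 0$ holds $\nu$ a.e., we also have
\[ \int \Phi^{+} \, d\nu = -\int \langle \nabla \zeta,\nabla v \rangle = \int |\nabla \zeta|^{2} + \int \zeta \Lap \Phi. \]
Inserting this in \eqref{outward} proves \eqref{outward2}.
\end{proof}

\begin{cor}\label{c:nondegeneracy}
There is $c_{2} > 0$ such that if $B(q,r) \subset B$ and $v \leq c_{2}r$ in $B(q,r)$, then $v = 0$ in $B(q,r/2)$. Also,
\begin{equation}\label{form5} \nu(B(q,r)) \lesssim \mu(B(q,2r)) + r^{Q-1} \qquad \text{whenever } B(q,2r) \subset B. \end{equation}
\end{cor}

\begin{proof}
Let $\Psi$ be smooth, non-positive in $B(1/2)$, and equal to $C(2^{Q-2} - \|\cdot\|^{2-Q})$ outside $B(1/2)$. Choose $C$ so that $\Psi \geq 1$ outside $B(3/4)$. For small $c_{2}$, Lemma \ref{l:minimiser}(3) applies to $\Phi = c_{2}r\Psi(\delta_{1/r}(q^{-1} \cdot))$ and gives the first claim. For \eqref{form5}, use \eqref{outward2} with a bump function of height $r$ adapted to $B(q,r)$.
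\end{proof}

\begin{lemma}\label{l:top}
We have $v_{k} \to \Lambda x^{+}$ in $L^{1}(B)$.
\end{lemma}

\begin{proof}
Write $w_{0} := \Lambda x^{+}$, and define $\calJ_{\infty}$ like $\calJ_{k}$, with $U$ in place of $u_{k}$. We have $v_{k}^{0} \to w_{0}$ in $W^{1,2}(B)$, and $\{v_{k}^{0} > 0\} \subset \{w_{0} > 0\}$. Therefore $(v_{k})$ is bounded in $W^{1,2}(B)$, and any weak limit $w$ satisfies
\[ 0 \leq w \leq U, \qquad w - w_{0} \in W_{0}^{1,2}(B), \qquad \calJ_{\infty}(w) \leq \calJ_{\infty}(w_{0}). \]
The measures $\Lap U$ and $\Lap w_{0}$ are carried by $\{U = 0\}$, where $w - w_{0}$ vanishes. So $\int_{B} \langle \nabla (w - w_{0}),\nabla (w_{0} - U) \rangle = 0$. Since $|\nabla (w - w_{0})| = \Lambda$ a.e. on $\{w = 0 < x\}$,
\[ 0 \geq \calJ_{\infty}(w) - \calJ_{\infty}(w_{0}) \geq \int_{B} |\nabla (w - w_{0})|^{2} - |\{w = 0 < x\}| \geq (1 - \Lambda^{-2})\int_{B} |\nabla (w - w_{0})|^{2}. \]
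As $\Lambda > 1$, we conclude that $w = w_{0}$.
\end{proof}

\section{The free boundary is flat at all scales}\label{s:flat}

We have no information on $\mu_{k}$ outside $K_{k}$ except that its mass is small. So we only look at points where this part of $\mu_{k}$ is small at all scales. Let $F_{k}$ be the set of points $p \in B(4) \cap \{v_{k} = 0\} \cap \overline{\{v_{k} > 0\}}$ such that
\begin{equation}\label{clean} \mu_{k}(B(p,r) \setminus K_{k}) \leq \eta_{k}r^{Q-1} \qquad \text{for all } r \leq 100. \end{equation}

\begin{lemma}\label{l:exceptional}
We have $\nu_{k}(B(4) \setminus F_{k}) \lesssim \eta_{k}$.
\end{lemma}

\begin{proof}
The measure $\nu_{k}$ is carried by $\{v_{k} = 0\} \cap \overline{\{v_{k} > 0\}}$. If \eqref{clean} fails for some $p \in B(4)$ and $r$, then $r^{Q-1} < \eta_{k}$. For each such $p$, choose a failing radius which exceeds half the supremum of the failing radii. By the $5r$ covering theorem, we can select disjoint balls $B(p_{i},r_{i})$ of this kind such that the balls $B(p_{i},5r_{i})$ cover all the failing points. Then $\sum r_{i}^{Q-1} \leq \eta_{k}$. Since \eqref{clean} holds for the balls $B(p_{i},10r_{i})$, the estimates \eqref{form4} and \eqref{form5} give $\nu_{k}(B(p_{i},5r_{i})) \lesssim r_{i}^{Q-1}$.
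\end{proof}

By \eqref{form4}, \eqref{form5}, and Lemma \ref{l:growth},
\begin{equation}\label{form6} \nu_{k}(B(p,r)) \lesssim r^{Q-1} \quad \text{and} \quad \sup_{B(p,r)} v_{k} \lesssim r, \qquad p \in F_{k}, \ r \leq 24. \end{equation}

\subsection{Limit functions}
Take a sequence of indices $k \to \infty$, points $p_{k} \in F_{k}$, and radii $r_{k} \leq 8$. By \eqref{form6}, the functions $w_{k} := (v_{k})_{p_{k},r_{k}}$ are uniformly bounded in $B(3)$. Along a subsequence, they converge in $L^{1}_{\loc}(B(3))$ to a subharmonic function $w$. We may also assume that the sets $\delta_{1/r_{k}}(p_{k}^{-1} \cdot K_{k})$ converge in the Kuratowski sense to a closed set $K_{\infty}$, possibly empty. We call $w$ a \emph{limit function}.

\begin{lemma}\label{l:limit}
The limit functions are equicontinuous in $B(2)$, and each of them has the following properties.
\begin{enumerate}
\item If $q \in B(2) \cap \overline{\{w > 0\}}$ and $s \leq 1/2$, then $\sup_{B(q,s)} w \gtrsim s$. Also, $0 \in \partial \{w > 0\}$.
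\item On a compact subset of the interior of $\{w = 0\}$, we have $w_{k} = 0$ for large $k$.
\item $w \in \calV_{\epsilon}(B(2))$. If $K_{\infty} = \emptyset$, then $w \in \calV_{0}(B(2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{l:minimiser} and Corollary \ref{c:nondegeneracy} are invariant under rescaling, so they apply to $w_{k}$ and the rescaled measures $\mu_{k}$. By \eqref{clean}, these measures tend to zero on compact subsets of $B(3) \setminus K_{\infty}$. By \eqref{form4}, \eqref{form5}, and \eqref{clean}, the measure $\Lap w$ gives mass $\lesssim s^{Q-1}$ to small balls of radius $s$. So (P1) and (P4) give equicontinuity.

Claims (1) and (2) follow from Corollary \ref{c:nondegeneracy} and the last part of (P2). Here $w(0) = 0$ by \eqref{form6}, and $0 \in \overline{\{w > 0\}}$ by (2), since $0 \in \overline{\{w_{k} > 0\}}$.

By Lemma \ref{l:slope}, $w$ vanishes on $K_{\infty} \cap B(3)$, and (V1) holds at the points of this set. Suppose that $w(q) > 0$, and apply \eqref{outward2} to a bump function $\Phi$ near $q$ with $\Phi < w$ on its support. The right hand side tends to zero, so $w$ is harmonic near $q$.

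\emph{Condition (V1) outside $K_{\infty}$.} Suppose that $q \notin K_{\infty}$, $\phi \leq w$ near $q$, $\phi(q) = w(q) = 0$, and $|\nabla \phi(q)| > 1$. Let
\[ \Phi_{0} := (1 - a)\phi + M\phi^{2} - a|\cdot - q|_{E}^{2}, \]
with $a > 0$ small and $M$ large. On a small closed Euclidean ball $D$ centred at $q$ and disjoint from $K_{\infty}$, we have
\[ \Lap \Phi_{0} > 0, \qquad |\nabla \Phi_{0}| > 1, \qquad \Phi_{0} \leq w - a|\cdot - q|_{E}^{2}. \]
Let $\chi$ be a cut-off function supported in the interior of $D$ and equal to $1$ on $\tfrac{1}{2}D$. Put $\Phi := \chi(\Phi_{0} + s) - (1 - \chi)$. For small $s > 0$, we have $\Phi < w$ outside $\tfrac{1}{2}D$.

Apply \eqref{outward} with $\zeta_{k} = (\Phi - w_{k})^{+}$. Since $|\nabla \zeta_{k}| > 1$ a.e. on $\{w_{k} = 0 < \Phi\} \cap \tfrac{1}{2}D$, the measure of this set is at most $\int |\nabla \zeta_{k}|^{2}$. The measure of $\{w_{k} = 0 < \Phi\} \setminus \tfrac{1}{2}D$ tends to zero, and so does the term involving $\mu_{k}$. In the limit, $\int (\Phi - w)^{+}\Lap \Phi \leq 0$. This is impossible, since $\Phi(q) > w(q)$. Hence $|\nabla \phi(q)| \leq 1$.

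\emph{Condition (V2).} Suppose that $q \in \partial \{w > 0\}$, $w \leq \phi^{+}$ near $q$, $\phi(q) = 0$, and $0 < |\nabla \phi(q)| < 1$. Let
\[ \Phi := (1 + a)\phi - M\phi^{2} + a|\cdot - q|_{E}^{2} - s. \]
Choose $a$, $M$, $D$, and $s$ in this order. We can arrange that $\Lap \Phi < 0$ and $|\nabla \Phi| < 1$ on $D$, and that $\Phi > w$ on the intersection of $\overline{\{w > 0\}}$ with the closure of $D \setminus \tfrac{1}{2}D$. By (P2) and claim (2), $w_{k} \leq \Phi^{+}$ on $D \setminus \tfrac{1}{2}D$ for large $k$. Lemma \ref{l:minimiser}(3) extends this inequality to $D$. Hence $w$ vanishes near $q$, a contradiction.
\end{proof}

\subsection{Flatness}

\begin{proposition}\label{p:flat}
Let $w$ be a limit function obtained from radii $r_{k} \leq 4$. Then $w$ is $\kappa'$-flat in $B(1)$. If in addition $\dist(p_{k},K_{k})/r_{k} \to \infty$, then $w = \ell_{e}^{+}$ in $B(1)$ for some unit vector $e$.
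\end{proposition}

\begin{proof}
For a function $h$ on $B(1)$, define
\[ \beta(h) := \min_{|e| = 1} \int_{B(1)} \left[\big(h - (\ell_{e} + \kappa)^{+}\big)^{+} + \big((\ell_{e} - \kappa)^{+} - h\big)^{+}\right]. \]
By equicontinuity and Lemma \ref{l:limit}(1), there is $\gamma > 0$ such that every limit function with $\beta(w) \leq \gamma$ is $4\kappa$-flat in $B(1/2)$. Write $s_{m} := 8(\rho_{0}/2)^{m}$. We claim that, for large $k$,
\begin{equation}\label{form7} \beta\big((v_{k})_{p,s_{m}}\big) \leq \gamma, \qquad p \in F_{k}, \ m \geq 0. \end{equation}

For $m = 0$, Lemma \ref{l:top} shows that the only possible limit function is $\Lambda x^{+}$. It is $\kappa$-flat in $B(1)$, since $\Lambda - 1 \leq 2\epsilon \leq \kappa$. So \eqref{form7} holds for $m = 0$ and large $k$.

If the claim fails, choose points $p_{k}$ and the first indices $m_{k} \geq 1$ at which it fails. A limit function $w$ obtained from the radii $s_{m_{k} - 1}$ satisfies $\beta(w) \leq \gamma$, so it is $4\kappa$-flat in $B(1/2)$. By Proposition \ref{p:improvement}, it is $\tfrac{\kappa}{2}$-flat in $B(\rho_{0}/2)$. Thus $\beta((v_{k})_{p_{k},s_{m_{k}}}) \to 0$, a contradiction.

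Given $r_{k} \leq 4$, apply \eqref{form7} with the smallest radius $s_{m} \geq 2r_{k}$. Since $s_{m}/r_{k} \leq 4/\rho_{0}$, we get the first statement.

Suppose that $\dist(p_{k},K_{k})/r_{k} \to \infty$. Then $r_{k} \to 0$, because $0 \in K_{k}$. Applying the previous results to the multiples of $r_{k}$, we may assume that $w \in \calV_{0}(\He)$ and that $w$ is $\kappa'$-flat in every ball $B(R)$. We iterate Proposition \ref{p:improvement} $m$ times, starting from $B(\rho_{0}^{-m})$. This shows that $w$ is $8^{-m}\kappa'$-flat in $B(1)$ for every $m$.
\end{proof}

\begin{cor}\label{c:rectifiable}
For large $k$, we have $\nu_{k}(B(p,r)) \sim r^{Q-1}$ for all $p \in F_{k}$ and $r \leq 4$. Moreover, $F_{k}$ is rectifiable.
\end{cor}

\begin{proof}
Let $w$ be a limit function obtained from radii $r_{k} \leq 4$. It differs from some $\ell_{e}^{+}$ by at most $\kappa'$ in $B(1)$. Testing with a bump function, and taking $\kappa$ small, we find that $\Lap w(B(1/2)) \gtrsim 1$. Also, $w$ is positive on a ball of fixed radius in $B(1)$. By Lemma \ref{l:limit}(2), $w_{k}$ vanishes on another such ball for large $k$.

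The points $p_{k}$ and radii $r_{k}$ were arbitrary. So, for large $k$, all $p \in F_{k}$, and all $r \leq 4$, we have $\nu_{k}(B(p,r)) \gtrsim r^{Q-1}$, and both $\{v_{k} > 0\}$ and $\{v_{k} = 0\}$ occupy a fixed proportion of $B(p,r)$. Now apply \eqref{form6}, Lemma \ref{l:minimiser}(2), and Theorem \ref{t:FSSC}.
\end{proof}

\section{The contact set has positive measure}\label{s:contact}

Since $K$ is purely unrectifiable, Corollary \ref{c:rectifiable} implies that $\calH(F_{k} \cap K_{k}) = 0$ for large $k$. We will show that this contradicts Theorem \ref{main3}. We omit the index $k$ from $v,\mu,\nu$ and from the objects built below. The notation $o(1)$ refers to $k \to \infty$.

By \eqref{form6}, we have $\nu(F_{k} \cap K_{k}) = 0$. By Lemma \ref{l:exceptional}, there is a compact set $F \subset F_{k} \setminus K_{k}$ with
\begin{equation}\label{form8} \nu(B(4) \setminus F) = o(1). \end{equation}
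Lemma \ref{l:top} shows that $\nu \rightharpoonup \Lambda \Lap x^{+}$. Together with Corollary \ref{c:rectifiable} and \eqref{form8}, this implies that $F$ converges to $\W$ locally in $B(4)$, in the Hausdorff sense. Hence
\begin{equation}\label{form9} \dist(\cdot,F) \to |x| \qquad \text{uniformly in } B(3/2). \end{equation}
We fix a small scale $\tau := \dist(F,K_{k})/k > 0$.

\subsection{Whitney balls}
The function $v$ may vanish on small sets far from $F$, so we have to regularise it. Let $\sigma := 10^{-4}$. Choose a Whitney cover of $\He \setminus F$ by balls $B_{i} := B(q_{i},\sigma \rho_{i})$, where $\rho_{i} := \dist(q_{i},F)$ and the balls $\tfrac{1}{10}B_{i}$ are disjoint. Let $(\varphi_{i})$ be a subordinate partition of unity with $|\nabla^{m}\varphi_{i}| \lesssim_{m} \rho_{i}^{-m}$. The balls $B(q_{i},\rho_{i}/2)$ have bounded overlap. For the balls close to $B(1)$, we have $\rho_{i} \leq 2$, and we define
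\[ h_{i} := v + G \ast (\nu|_{2B_{i}}) \qquad \text{and} \qquad V := \sum_{i} \varphi_{i}h_{i}. \]
Each $h_{i}$ is harmonic in $2B_{i}$. If $B_{l}$ meets $B_{i}$, then $h_{l} - h_{i}$ is harmonic in $2B_{l} \cap 2B_{i}$, and its $L^{1}$ norm there is $\lesssim \rho_{i}^{2}\nu(10B_{i})$. Interior estimates give
\begin{equation}\label{form10} |\nabla^{m}(V - h_{i})| \lesssim_{m} \rho_{i}^{2-Q-m}\nu(10B_{i}) \qquad \text{in } B_{i}. \end{equation}

We call $B_{i}$ \emph{high} if $\fint_{B_{i}} v \geq \rho_{i}/10$. Let $I$ be the finite set of indices $i$ such that $B_{i}$ is high, meets $B(1)$, and has $\rho_{i} \geq \tau$. Let $I_{\mathrm{side}}$ consist of the indices $i \in I$ for which $B_{i}$ meets a Whitney ball that is not high. Let $I_{\mathrm{low}} := \{i \in I : \rho_{i} \leq 2\tau\}$.

\begin{lemma}\label{l:whitney}
For large $k$, the following statements hold uniformly in $i \in I$.
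\begin{enumerate}
\item In $B_{i}$, we have $V \sim \rho_{i}$ and $\mathfrak{e}[V] \leq \kappa_{1}$.
\item If $i \in I_{\mathrm{low}}$, then $\mathfrak{e}[V] = o(1)$ in $B_{i}$.
\item If $i \in I_{\mathrm{side}}$, then $\nu(B(q_{i},\rho_{i}/2)) \gtrsim \rho_{i}^{Q-1}$.
\item $\nu(10B_{i}) \lesssim \mu(20B_{i} \setminus K_{k}) + o(1)\nu(40B_{i})$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove the statements along a subsequence of an arbitrary sequence of indices $i = i(k)$. Translate a point of $F$ nearest to $q_{i}$ to the origin, and rescale so that $\rho_{i} = 1$. We apply Proposition \ref{p:flat} with the radii $2\rho_{i}$. Along a subsequence, $q_{i}$ converges, and $v$ converges in $B(2)$ to a continuous function $w$. This function is harmonic in $\{w > 0\}$, and $|w - \ell_{e}^{+}| \leq 2\kappa'$ for some unit vector $e$. We may assume that $2\kappa' \leq \sigma$.

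Since $B_{i}$ is high, $\ell_{e}(q_{i}) \geq 1/11$ for large $k$. So $w \geq 1/15$ on the closure of $100B_{i}$, and $w$ is harmonic near this set. Consequently,
\begin{equation}\label{form11} \nu(40B_{i}) = o(1). \end{equation}
By \eqref{form10}, $V - w \to 0$ in $B_{i}$, together with all derivatives. Interior estimates for $w - \ell_{e}$ give $\mathfrak{e}[w] \leq C\kappa'$ in $B_{i}$, where $C$ depends only on $n$. This proves (1) if $\kappa$ is small. If $i \in I_{\mathrm{low}}$, then the last part of Proposition \ref{p:flat} applies, by the choice of $\tau$. In that case $\mathfrak{e}[w] = 0$, which proves (2).

If $i \in I_{\mathrm{side}}$, then $\ell_{e}(q_{i}) \leq 1/9$ for large $k$. So $B(q_{i},1/2)$ contains a ball of radius $1/4$ centred on $\{\ell_{e} = 0\}$. Testing $\nu = \Lap v$ with a bump function on this ball gives (3), if $\kappa$ is small.

For (4), recall that the limit $w$ vanishes on $K_{\infty}$. Hence $20B_{i} \cap K_{k} = \emptyset$ for large $k$. We apply \eqref{outward2} with a bump function of height $1/100$, constant on $10B_{i}$ and supported in $20B_{i}$. This gives
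\[ \nu(10B_{i}) \lesssim \mu(20B_{i} \setminus K_{k}) + |\{v < \tfrac{1}{100}\} \cap 20B_{i}|. \]
By \eqref{form11}, the harmonic function $v + G \ast (\nu|_{40B_{i}})$ approaches $w$ uniformly in $20B_{i}$. So it is at least $1/20$ there for large $k$. By (P4) and \eqref{form11},
\[ |\{v < \tfrac{1}{100}\} \cap 20B_{i}| \leq |\{G \ast (\nu|_{40B_{i}}) \geq \tfrac{1}{25}\}| \lesssim \nu(40B_{i})^{Q/(Q-2)} = o(1)\nu(40B_{i}). \]
This proves (4), which is invariant under rescaling.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Let $\chi := \sum_{i \in I} \varphi_{i}$. Fix a non-negative function $\psi \in C_{c}^{\infty}(B(1))$ with $\psi(0) > 0$. By Lemma \ref{l:whitney}(1), Theorem \ref{main3} applies to $V$ on the support of $\chi$. We multiply \eqref{rellich} by $\chi \psi$, discard the non-negative term, and integrate by parts. With \eqref{form10}, the result is
\begin{equation}\label{form12} \int \chi \langle \nabla \psi,\calR[V] \rangle \leq \int \psi|\nabla \chi||\calR[V]| + C\sum_{i \in I} \nu(10B_{i}). \end{equation}

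The right hand side tends to zero. Indeed, $\nu(B(10)) \lesssim 1$, since the functions $v_{k}$ are uniformly bounded. By Lemma \ref{l:whitney}(4) and bounded overlap,
\[ \sum_{i \in I} \nu(10B_{i}) \lesssim \eta_{k}^{2} + o(1)\nu(B(10)) = o(1). \]
In $B(1)$, the function $\nabla \chi$ vanishes outside the balls $B_{i}$ with $i \in I_{\mathrm{side}} \cup I_{\mathrm{low}}$. By Lemma \ref{l:whitney}(1)--(2),
\[ \int \psi|\nabla \chi||\calR[V]| \lesssim \sum_{i \in I_{\mathrm{side}}} \rho_{i}^{Q-1} + o(1)\sum_{i \in I_{\mathrm{low}}} \rho_{i}^{Q-1}. \]
The balls $B(q_{i},\rho_{i}/2)$ lie in $B(4) \setminus F$. So the first sum is $o(1)$, by Lemma \ref{l:whitney}(3) and \eqref{form8}. For $i \in I_{\mathrm{low}}$, the balls $B(q_{i},2\rho_{i})$ have bounded overlap, and each has $\nu$ measure $\gtrsim \rho_{i}^{Q-1}$ by Corollary \ref{c:rectifiable}. So the second sum is $\lesssim \nu(B(10)) \lesssim 1$.

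We finally compute the limit of the left hand side of \eqref{form12}. By Lemma \ref{l:top} and \eqref{form9}, on compact subsets of $B(1) \cap \{x < 0\}$ we have $\chi = 0$ for large $k$. On compact subsets of $B(1) \cap \{x > 0\}$ we have $\chi = 1$ for large $k$, and $V \to \Lambda x$ with all derivatives, by \eqref{form10}. Moreover, $\chi|\calR[V]| \lesssim 1$. By dominated convergence and the last statement of Theorem \ref{main3},
\[ \int \chi \langle \nabla \psi,\calR[V] \rangle \to -c_{\Lambda}\int_{\{x > 0\}} X\psi = c_{\Lambda}\int_{\W} \psi \, d\xi > 0. \]
This contradicts \eqref{form12}. Hence $S$ is rectifiable, and the proofs of Theorems \ref{main2} and \ref{main1} are complete. \qed

\begin{thebibliography}{99}

\bibitem{AC} H.~W. Alt and L.~A. Caffarelli. Existence and regularity for a minimum problem with free boundary. \emph{J. Reine Angew. Math.} 325 (1981).

\bibitem{AHM} J. Azzam, S. Hofmann, J.~M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, and A. Volberg. Rectifiability of harmonic measure. \emph{Geom. Funct. Anal.} 26 (2016).

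\bibitem{Bi} C.~J. Bishop. Some questions concerning harmonic measure. In \emph{Partial differential equations with minimal smoothness and applications}. Springer, 1992.

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli, and F. Uguzzoni. \emph{Stratified Lie groups and potential theory for their sub-Laplacians}. Springer, 2007.

\bibitem{Bo} J.-M. Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier} 19 (1969).

\bibitem{BHMN} S. Bortz, S. Hofmann, J.~M. Martell, and K. Nystr\"om. Solvability of the $L^{p}$ Dirichlet problem for the heat equation is equivalent to parabolic uniform rectifiability in the case of a parabolic Lipschitz graph. \emph{Invent. Math.} 239 (2025).

\bibitem{Bu} D. Bucur. Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian. \emph{Arch. Ration. Mech. Anal.} 206 (2012).

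\bibitem{CGN} L. Capogna, N. Garofalo, and D.-M. Nhieu. Properties of harmonic measures in the Dirichlet problem for nilpotent Lie groups of Heisenberg type. \emph{Amer. J. Math.} 124 (2002).

\bibitem{CS} H. Chang-Lara and O. Savin. Boundary regularity for the free boundary in the one-phase problem. \emph{Contemp. Math.} 723 (2019).

\bibitem{CLY} V. Chousionis, S. Li, and R. Young. The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group. Preprint, 2022.

\bibitem{CM} V. Chousionis and P. Mattila. Singular integrals on self-similar sets and removability for Lipschitz harmonic functions in Heisenberg groups. \emph{J. Reine Angew. Math.} 691 (2014).

\bibitem{Da} B.~E.~J. Dahlberg. Estimates of harmonic measure. \emph{Arch. Ration. Mech. Anal.} 65 (1977).

\bibitem{DS} D. De Silva. Free boundary regularity for a problem with right hand side. \emph{Interfaces Free Bound.} 13 (2011).

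\bibitem{ENV} V. Eiderman, F. Nazarov, and A. Volberg. The $s$-Riesz transform of an $s$-dimensional measure in $\R^{2}$ is unbounded for $1 < s < 2$. \emph{J. Anal. Math.} 122 (2014).

\bibitem{Fe} H. Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem{FFM} F. Ferrari, N. Forcillo, and E.~M. Merlino. Regularity for almost minimizers of a one-phase Bernoulli-type functional in Carnot groups of step two. \emph{Calc. Var. Partial Differential Equations} 64 (2025).

\bibitem{FSSC} B. Franchi, R. Serapioni, and F. Serra Cassano. Rectifiability and perimeter in the Heisenberg group. \emph{Math. Ann.} 321 (2001).

\bibitem{HLMN} S. Hofmann, P. Le, J.~M. Martell, and K. Nystr\"om. The weak-$A_{\infty}$ property of harmonic and $p$-harmonic measures implies uniform rectifiability. \emph{Anal. PDE} 10 (2017).

\bibitem{Je} D. Jerison. The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, I and II. \emph{J. Funct. Anal.} 43 (1981).

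\bibitem{KT} C.~E. Kenig and T. Toro. Free boundary regularity for harmonic measures and Poisson kernels. \emph{Ann. of Math.} 150 (1999).

\bibitem{LV} J.~L. Lewis and A.~L. Vogel. Symmetry theorems and uniform rectifiability. \emph{Bound. Value Probl.} (2007).

\bibitem{Me} A. Merlo. Marstrand--Mattila rectifiability criterion for $1$-codimensional measures in Carnot groups. arXiv:2007.03236.

\bibitem{NTV} F. Nazarov, X. Tolsa, and A. Volberg. The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions. \emph{Publ. Mat.} 58 (2014).

\bibitem{OV} T. Orponen and M. Villa. Sub-elliptic boundary value problems in flag domains. arXiv:2006.08293.

\bibitem{Po} Ch. Pommerenke. On conformal mapping and linear measure. \emph{J. Anal. Math.} 46 (1986).

\bibitem{TW} N.~S. Trudinger and X.-J. Wang. On the weak continuity of elliptic operators and applications to potential theory. \emph{Amer. J. Math.} 124 (2002).

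\end{thebibliography}

\end{document}
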